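\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\opt}{\mathrm{opt}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\tG}{\tilde{G}}
\newcommand{\tc}{\tilde{c}}
\DontPrintSemicolon

\title{Combinatorial Maximum Flow\\ via Random Rounding and Cut Sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bernstein, Blikstad, Li, Saranurak, and Tu showed that a maximum flow in an $n$-vertex directed graph with capacities in $\{1,\dots,U\}$ can be found in $O(n^2\log^{19}n\log U)$ time with high probability. We give a short, self-contained proof of their theorem, with the better bound $O(n^2\log^6 n\log(nU))$. It uses no expander decomposition, cut-matching game, dynamic tree, or continuous optimization.

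We round the capacities at random so that only $O(n\log n)$ units of flow are needed, and route these units one path at a time by sampling edges from cuts. The resulting flow orders the vertices, and this order reduces the original problem to approximate flow in an acyclic graph. The path search is a variant of one by Li, Li, and Zhang. The new ingredients are the reduction and an elementary data structure that samples an edge from a changing cut in polylogarithmic amortized time.
\end{abstract}

\section{Introduction}

The input to the maximum flow problem is a directed graph with $n$ vertices, $m$ edges, integer capacities, and two terminals. This paper asks how much machinery is needed to solve it in $\tO(n^2)$ time, which is near-linear for dense graphs.\footnote{The notation $\tO(\cdot)$ suppresses factors polylogarithmic in $n$. When discussing earlier work we assume polynomially bounded capacities.}

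\paragraph{Continuous Methods.}
The classical approaches, augmenting paths \cite{FF56} and push-relabel \cite{GT88}, led to a running time of $\tO(m\min\{m^{1/2},n^{2/3}\})$ \cite{GR98}. Interior point methods combined with dynamic data structures later gave $\tO(m+n^{1.5})$ \cite{BLL21} and $m^{1+o(1)}$ \cite{CKL22}. Li and Wice \cite{LW26} obtained the latter bound without the outer interior point method, while keeping a dynamic data structure for minimum-ratio cuts. Most recently, Wice \cite{Wic26} obtained $\tO(m)$ expected time by running an accelerated stochastic coordinate method on the cuts of a congestion approximator.

\paragraph{Weighted Push-Relabel.}
Bernstein, Blikstad, Saranurak, and Tu \cite{BBST24} introduced a weighted form of push-relabel. On a directed acyclic graph (DAG) it finds a constant-factor approximate flow in $\tO(n^2)$ time, using the topological order. For general graphs they derived a substitute order from a directed expander hierarchy and obtained $n^{2+o(1)}$ time. Bernstein, Blikstad, Li, Saranurak, and Tu \cite{BBLST25} simplified this approach and reached $O(n^2\log^{19}n\log U)$. Their proof builds a weak expander hierarchy with shortcut edges, and then maps flows on the shortcuts back to the graph. It relies on a directed non-stop cut-matching game \cite{FLL25}, link-cut trees, and flow rounding. Expander hierarchies also underlie the reduction of Haeupler, Jiang, and Saranurak \cite{HJS26} from exact flow to approximate flow in DAGs.

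\paragraph{Sampling Augmenting Paths.}
Another line of work looks for each augmenting path among a few sampled edges. Karger and Levine \cite{KL15} found an undirected flow of value $F$ in $\tO(m+nF)$ time this way. Li \cite{Li26} obtained $(m+nF)n^{o(1)}$ for uncapacitated directed graphs by reweighting the edges to balance all cuts. Li, Li, and Zhang \cite{LLZ26} replaced this reweighting by a simple stochastic rule, on the way to an $n^{2+o(1)}$-time algorithm for general matching. Their algorithm is for unit capacities, and it samples edges from cuts in $m^{o(1)}$ amortized time using expander techniques.

\paragraph{Our Result.}
We give an elementary proof of the main theorem of \cite{BBLST25}.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that computes a maximum $(s,t)$-flow in an $n$-vertex directed graph with capacities in $\{1,\dots,U\}$. Its output is always correct, and for every constant $\gamma$ it runs in $O(n^2\log^6 n\log(nU))$ time with probability at least $1-n^{-\gamma}$.
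\end{theorem}

With the usual convention $U\ge2$, the bound is $O(n^2\log^7 n\log U)$. Stopping the algorithm at this time limit therefore gives the theorem of \cite{BBLST25}, with $\log^7n$ in place of $\log^{19}n$. The only outside tools in the proof are the max-flow min-cut theorem, Chernoff bounds, and balanced search trees. Our aim is simplicity, and the running time does not improve on \cite{BLL21,Wic26}. We also do not recover the deterministic algorithm of \cite{BBLST25} for vertex capacities.

\paragraph{Techniques.}
Two of our four components are adapted from earlier work and are proved here in full.
\begin{itemize}
\item The DAG algorithm in Section~\ref{sec:dag} is a version of \cite[Corollary~4.9]{BBST24}. We avoid link-cut trees by using the large-excess, lowest-label rule of Ahuja and Orlin \cite{AO89}.
\item The path search in Section~\ref{sec:small} follows \cite{LLZ26}, the work closest to ours. The idea of reweighting only the sampled edge is theirs, as is the idea of tracking reciprocal weights along the flow that remains to be routed. We change the update rule, which shortens the analysis, and we allow integer capacities.
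\end{itemize}
To our knowledge the other two components are new.
\begin{itemize}
\item Section~\ref{sec:maxflow} reduces arbitrary capacities to flow value $O(n\log n)$. Preserving cuts by sampling is a classical idea \cite{Kar99}. The additional step is a union bound over all vertex orders, which lets us recover a flow in the original graph.
\item Section~\ref{sec:sampler} solves the cut sampling problem of \cite{LLZ26} in $O(\log^3n)$ amortized expected time, without expanders. It borrows two standard devices: sampling from the smaller side of a cut \cite{HK99}, and the logarithmic method for insertions \cite{BS80}.
\end{itemize}

\section{Preliminaries}

We work on a word RAM with $\Theta(\log(nU))$-bit words, in which a uniform random integer from a given range takes constant time. Throughout, $n\ge2$, and $[P]$ is $1$ if the statement $P$ holds and $0$ otherwise.

\paragraph{Graphs and Cuts.}
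A graph $G$ on vertex set $V$ is given by capacities $c:V\times V\to\mathbb{Z}_{\ge0}$ with $c(v,v)=0$. Its \emph{edges} are the pairs of positive capacity. The terminals $s\ne t$ are fixed. A \emph{cut} is a set $S\subseteq V$ with $s\in S$ and $t\notin S$. For any $S\subseteq V$, let $\partial^+S=S\times(V\setminus S)$ and $\partial^-S=(V\setminus S)\times S$. Edges in $\partial^+S$ are \emph{outgoing}, edges in $\partial^-S$ are \emph{incoming}, and both kinds \emph{cross} $S$. A function applied to a set of pairs denotes the sum over that set.

An \emph{order} is a bijection $\tau:V\to\{1,\dots,n\}$. The DAG $G_\tau$ consists of the edges $(u,v)$ of $G$ with $\tau(u)<\tau(v)$.

\paragraph{Flows.}
A \emph{pseudoflow} is a function $f:V\times V\to\mathbb{Z}$ with $f(u,v)=-f(v,u)\le c(u,v)$ for all $u,v$. Pushing $\delta$ units along $(u,v)$ adds $\delta$ to $f(u,v)$ and subtracts it from $f(v,u)$. The \emph{residual graph} $G_f$ has capacities $c_f=c-f$.

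A pseudoflow is a \emph{flow} if $\sum_vf(u,v)=0$ for all $u\notin\{s,t\}$. Its \emph{value} is $|f|=\sum_vf(s,v)$, and $f(\partial^+S)=|f|$ for every cut $S$. Let $\opt(G)$ be the maximum value of a flow.

\begin{fact}[\cite{FF56}]\label{fact:ff}
We have $\opt(G)=\min_Sc(\partial^+S)$, where $S$ ranges over cuts. If $f$ is a flow in $G$, then $\opt(G_f)=\opt(G)-|f|$, and adding any flow in $G_f$ to $f$ gives a flow in $G$. In particular, $f$ is maximum if and only if $G_f$ has no $(s,t)$-path.
\end{fact}

\begin{fact}[Chernoff bounds, see {\cite[Chapter~4]{MU17}}]\label{fact:chernoff}
Let $Y$ be a sum of independent $\{0,1\}$-valued random variables, with mean $\mu$. Then $\Pr[Y\le\mu/2]\le e^{-\mu/8}$, and $\Pr[Y\ge2\mu']\le e^{-\mu'/3}$ for every $\mu'\ge\mu$.
\end{fact}

\paragraph{Weighted Lists.}
A \emph{weighted list} stores up to $n^{O(1)}$ items with nonnegative integer weights of size $n^{O(1)}$. It can insert, delete, or reweight an item, report the total weight, and draw an item with probability proportional to its weight. A balanced search tree with subtree sums performs each operation in $O(\log n)$ time.

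\section{Technical Overview}

By repeating on the residual graph, it is enough to find a constant fraction of the maximum flow. A DAG can be handled directly, so it is enough to find an order $\tau$ with $\opt(G_\tau)=\Omega(\opt(G))$. Such an order exists: take a topological order of an acyclic maximum flow.

\paragraph{Finding the Order in a Coarser Graph.}
Scale the capacities so that the maximum flow has value $\Theta(n\log n)$, and round each of them at random to an integer. A flow in the rounded graph need not be feasible in $G$, since it may use tiny edges that were rounded up. We therefore keep only its topological order. There are at most $n!\,2^n$ pairs of an order and a cut, few enough for a union bound at this scale. Hence any order that supports a large flow in the rounded graph also supports one in $G$.

\paragraph{Routing a Small Flow.}
We now need $\tO(n)$ augmenting paths and can afford $\tO(n)$ time for each. We grow a set $S$ from $s$ by drawing weighted random edges that cross $S$. An outgoing edge adds a vertex to $S$, and its weight is reset to $1$. An incoming edge is useless, and its weight is halved.

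The danger is that an edge needed later becomes too light to be found. In expectation, however, a draw raises the reciprocal weight of each incoming edge by about as much as it lowers that of each outgoing edge. The unrouted flow leaves $S$ more often than it enters, so the reciprocal weights along it stay polynomially bounded in expectation. Thus $O(\log n)$ different weights suffice, and an edge is halved only $O(\log n)$ times between resets.

\paragraph{Sampling from a Cut.}
We group the edges into bags, and try a random edge on the smaller side of a bag. The trial fails if this edge lies wholly on that side. With a small probability each trial also splits its bag along the current cut. The probability is chosen so that a failure is matched, in expectation, by a constant amount of movement of edges into bags of half the size. Such movement is limited, and hence so are the failures.

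\section{Weighted Push-Relabel on DAGs}\label{sec:dag}

\begin{lemma}\label{lem:dag}
Let $H$ be a graph on $\{1,\dots,n\}$ all of whose edges $(u,v)$ have $u<v$, and let $D$ be a positive integer. In $O(n^2\log^2n)$ time one can deterministically compute a flow in $H$ whose value is at least $D/2$ whenever $\opt(H)\ge D$.
\end{lemma}

\paragraph{The Algorithm.}
Set $h=8n$ and $\Delta=\lceil D/(4n)\rceil$. We maintain a pseudoflow $f$ and integer labels $d(v)$. The \emph{excess} of $v$ is $\ex(v)=D\cdot[v=s]+\sum_uf(u,v)$. A vertex $u\ne t$ is \emph{active} if $\ex(u)\ge\Delta$ and $d(u)<h$. A pair $(u,v)$ is \emph{admissible} if
\[
c_f(u,v)>0,\qquad d(u)>d(v),\qquad\text{and}\qquad |u-v|\text{ divides }d(u).
\]

\begin{algorithm}[ht]
\caption{Approximate flow in a DAG.}\label{alg:dag}
Set $f\gets0$ and $d\gets0$.\;
\While{some vertex is active}{
  Let $u$ be an active vertex of smallest label.\;
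  \lIf{some $(u,v)$ is admissible}{push $\min\{\Delta,c_f(u,v)\}$ units along it}
  \lElse{relabel $u$ by setting $d(u)\gets d(u)+1$}
}
\For{$v=n,\dots,1$ with $v\notin\{s,t\}$}{
  Reduce the flow on the edges entering $v$ until $\ex(v)=0$.\;
}
\Return $f$.\;
\end{algorithm}

The excesses are always nonnegative and sum to $D$. For $u<v$ we have $f(u,v)\ge0$, because $c(v,u)=0$. The sink never pushes and keeps label $0$. The final loop moves excess only to smaller-numbered vertices, and it leaves $\ex(t)$ unchanged since no flow leaves $t$. So the output is a flow, and its value is $\ex(t)$ at the end of the while loop.

\paragraph{Running Time.}
While $d(u)=k\ge1$, the only candidates for an admissible pair at $u$ are $(u,u\pm w)$ with $w$ dividing $k$. At label $0$ there are none. Over all $k<h$ this gives at most $2\sum_{w<n}h/w=O(n\log n)$ candidates per vertex, which we list with a sieve.

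An inadmissible candidate $(u,v)$ stays inadmissible until $u$ is relabeled. Indeed, either $d(v)\ge k$, which remains true, or $c_f(u,v)=0$, which remains true until $v$ pushes to $u$, and that requires $d(v)>k$. We may therefore scan the candidates of each label once. In total there are $O(n^2\log n)$ scanning steps and saturating pushes, and at most $nh$ relabels.

Every other push moves exactly $\Delta$ units. When a vertex $v\notin\{s,t\}$ receives a push, it is inactive by the choice of $u$ and has $d(v)<h$. So its excess is below $\Delta$ before the push, and it never reaches $2\Delta$. Also $\ex(s)\le D\le4n\Delta$. Thus relabels raise the nonnegative quantity $\sum_vd(v)\ex(v)$, initially $0$, by at most $6nh\Delta$ in total. No push raises it, and a push of $\Delta$ units lowers it by at least $\Delta$. There are therefore at most $6nh$ such pushes. With the active vertices in a search tree, the total time is $O(n^2\log^2n)$.

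\paragraph{Value of the Flow.}
Consider $f$ and $d$ at the end of the while loop.

\begin{claim}\label{claim:valid}
If $c_f(u,v)>0$, then $d(u)-d(v)\le|u-v|$.
\end{claim}
\begin{proof}
Otherwise some multiple $k$ of $|u-v|$ lies strictly between $d(v)$ and $d(u)$. When $u$ was relabeled from $k$ to $k+1$, the label of $v$ was below $k$ and $(u,v)$ was inadmissible, so $c_f(u,v)$ was $0$. Since then $v$ has had a smaller label than $u$ and has not pushed to $u$. So $c_f(u,v)$ is still $0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dag}]
Suppose $\opt(H)\ge D$. Let $f^*$ be a flow of value $D$, and let $g=f^*-f$. Then $\sum_vg(u,v)=\ex(u)-D\cdot[u=t]$. Moreover, $g(u,v)>0$ implies $c_f(u,v)>0$. Using $d(t)=0$ and applying Claim~\ref{claim:valid} to $(u,v)$ or $(v,u)$ according to the sign of $g(u,v)$, we get
\[
\sum_ud(u)\ex(u)=\sum_{u<v}g(u,v)\bigl(d(u)-d(v)\bigr)\le\sum_{u<v}\bigl(f^*(u,v)+f(u,v)\bigr)(v-u).
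\]
The right side is the sum over $1\le i<n$ of the amounts that $f^*$ and $f$ send from $\{1,\dots,i\}$ to $\{i+1,\dots,n\}$. Each amount is at most $D$, for $f$ because excesses are nonnegative. So the right side is at most $2nD$.

It follows that the vertices of label $h$ hold at most $2nD/h=D/4$ excess. Each remaining vertex other than $t$ holds at most $\Delta-1<D/(4n)$. Hence $\ex(t)\ge D/2$.
\end{proof}

\section{Small Flows: Augmenting Paths by Sampling}\label{sec:small}

This section finds a flow of small value together with a topological order for it.

\begin{lemma}\label{lem:small}
Let $G$ have $n$ vertices and $m$ edges, and let $K\le n^{O(1)}$ be a positive integer with $\opt(G)\ge K$. In $O((m+nK)\log^4n)$ expected time one can compute an order $\tau$ and a flow of value $K$ in $G_\tau$.
\end{lemma}

We use the following data structure, which is constructed in Section~\ref{sec:sampler}.

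\begin{lemma}[Cut Sampling]\label{lem:sampler}
Let $J=O(\log n)$. There is a data structure that maintains a set of edges on $V$ and a set $S\subseteq V$, both initially empty. Each edge $e$ has a \emph{level} $j(e)\in\{0,\dots,J\}$ and a \emph{weight} $2^{-j(e)}$. The operations are:
\begin{itemize}
\item insert an edge with a given level, or delete an edge;
\item move a vertex into or out of $S$;
\item \textsc{Sample}: provided that some edge crosses $S$, return a random crossing edge. Conditioned on the entire past, $e$ is returned with probability $2^{-j(e)}/W$, where $W$ is the total weight of the crossing edges.
\end{itemize}
The operations may be chosen adaptively. If their number is the random variable $Q$, the expected total time is $O(n+\E[Q]\log^3n)$.
\end{lemma}

\paragraph{The Algorithm.}
Set $J=\lceil\log_2(4n^3K^2)\rceil$. Algorithm~\ref{alg:small} keeps the edges of $G_f$ in the data structure, and changes a level by a deletion and an insertion. Levels carry over from one search to the next. We refer to a call to \textsc{Sample} as a \emph{draw}.

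\begin{algorithm}[ht]
\caption{Routing $K$ units of flow.}\label{alg:small}
Set $f\gets0$ and insert every edge at level $0$.\;
\While{$|f|<K$}{
  Set $S\gets\{s\}$.\;
  \While{$t\notin S$}{
    Draw $e=(u,v)$ by calling \textsc{Sample}.\;
    \lIf{$e$ is outgoing}{set $j(e)\gets0$ and add $v$ to $S$ with parent $u$}
    \lElse{set $j(e)\gets\min\{j(e)+1,J\}$}
  }
  \For{each edge $(u,v)$ of the $(s,t)$-path given by the parents}{
    Push one unit along $(u,v)$, and delete this edge if now $c_f(u,v)=0$.\;
    Set $j(v,u)\gets0$, inserting $(v,u)$ if it was absent.\;
  }
}
\end{algorithm}

At every draw $S$ is a cut and $|f|<\opt(G)$, so an outgoing residual edge exists and the draw is legal. Each outgoing draw enlarges $S$, so there are at most $nK$ outgoing draws in total.

\paragraph{Analysis.}
The main point is that the crossing edges are rarely all very light. Let $W_i$ be the total weight of the crossing edges at the $i$-th draw.

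\begin{claim}\label{claim:weight}
$\E\bigl[\sum_i1/W_i\bigr]\le4nK^2$, where the sum is over all draws.
\end{claim}
\begin{proof}
Fix a flow $f^*$ of value $K$ that is obtained by $K$ unit augmentations along simple paths. For the current $f$, let $g(e)=\max\{f^*(e)-f(e),0\}$. Then $g\le2K$, and $g$ is positive only on edges of $G_f$. Since $g(u,v)-g(v,u)=f^*(u,v)-f(u,v)$, at every draw we have
\begin{equation}\label{eq:net}
g(\partial^+S)-g(\partial^-S)=K-|f|\ge1.
\end{equation}
Consider the nonnegative potential
\[
\Phi=\sum_{e\text{ an edge of }G_f}g(e)\,2^{j(e)}.
\]
Initially $\Phi\le nK$. An augmentation increases $g$ only on the reverses of the path edges, by at most $1$ each, and it puts these edges at level $0$. So the $K$ augmentations add at most $nK$ to $\Phi$.

Now consider the $i$-th draw, conditioned on the past. It returns a crossing edge $e$ with probability $2^{-j(e)}/W_i$. If $e$ is incoming, then $\Phi$ grows by at most $g(e)2^{j(e)}$. If $e$ is outgoing, then $\Phi$ changes by $g(e)-g(e)2^{j(e)}\le2K-g(e)2^{j(e)}$. Writing $p_i$ for the conditional probability that the draw is outgoing, the expected change is at most
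\[
\frac{g(\partial^-S)-g(\partial^+S)}{W_i}+2Kp_i\le-\frac1{W_i}+2Kp_i
\]
by \eqref{eq:net}. Also, $\E[\sum_ip_i]$ is the expected number of outgoing draws, which is at most $nK$. Summing over the draws with $i\le N$ and using $\Phi\ge0$ gives
\[
\E\Bigl[\sum_{i\le N}1/W_i\Bigr]\le nK+nK+2K\cdot nK\le4nK^2.
\]
The claim follows by letting $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
Given the past, the $i$-th draw returns an edge of level $J$ with probability at most $n^22^{-J}/W_i$. By Claim~\ref{claim:weight} and the choice of $J$, the expected number of such draws is at most $1$. Every other incoming draw raises a level by one. Levels are set to $0$ at most $m+2nK$ times, and after each such time the edge in question is raised at most $J$ times before it is next set to $0$. So the expected number of draws is at most
\[
nK+1+J(m+2nK)=O((m+nK)\log n).
\]
Each draw causes $O(1)$ data structure operations. Each augmentation, together with resetting $S$, causes $O(n)$. By Lemma~\ref{lem:sampler}, Algorithm~\ref{alg:small} takes $O((m+nK)\log^4n)$ expected time.

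It remains to make $f$ acyclic and find $\tau$. Grow a simple path along edges of positive flow, starting at any unretired vertex whenever the path is empty. If the last vertex has no such edge to an unretired vertex, \emph{retire} it and drop it from the path. Otherwise follow such an edge. If this closes a cycle, remove one unit of flow around the cycle and cut the path back to the cycle's first vertex.

This preserves feasibility and the value of $f$. Each vertex dropped from the path is paid for by a retirement or by a unit of flow removed from an edge, and the positive entries of $f$ sum to at most $nK$. With a pointer into each adjacency list, the process takes $O(m+nK)$ time. A vertex retires only after the heads of all its flow-carrying edges, so we let $\tau$ be the reverse order of retirement.
\end{proof}

\section{The Maximum Flow Algorithm}\label{sec:maxflow}

We combine the last two sections to approximate the maximum flow, given a guess $B$ for its value.

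\begin{lemma}\label{lem:approx}
Given $G$ and a positive integer $B$, Algorithm~\ref{alg:approx} returns a flow in $G$ in $O(n^2\log^5n)$ time. If $B\le\opt(G)$, then with probability at least $1/2$ this flow has value at least $B/8$.
\end{lemma}

\begin{algorithm}[ht]
\caption{Approximate maximum flow.}\label{alg:approx}
Set $K\gets\lceil12n\ln(2n)\rceil$.\;
Independently for each edge $e$, round $2Kc(e)/B$ up or down to an integer $\tc(e)$ with $\E[\tc(e)]=2Kc(e)/B$. Let $\tG$ be the graph with capacities $\tc$.\;
Run Lemma~\ref{lem:small} on $\tG$ and $K$ to get an order $\tau$. If the run makes an illegal draw or exceeds four times its expected time bound, stop and return the zero flow.\;
Run Lemma~\ref{lem:dag} on $G_\tau$ with $D=\lceil B/4\rceil$, and return its flow.\;
\end{algorithm}

\paragraph{Correctness.}
The order $\tau$ depends on the rounding, so we need a statement about all orders at once.

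\begin{claim}\label{claim:round}
If $B\le\opt(G)$, then with probability at least $7/8$ both of the following hold.
\begin{enumerate}
\item[(a)] $\opt(\tG)\ge K$.
\item[(b)] Every order $\tau$ with $\opt(\tG_\tau)\ge K$ satisfies $\opt(G_\tau)>B/4$.
\end{enumerate}
\end{claim}
\begin{proof}
Fix a set $A$ of pairs. Then $\tc(A)$ has mean $2Kc(A)/B$ and is a sum of independent $\{0,1\}$-valued variables, some of them constant. By Fact~\ref{fact:chernoff},
\[
\Pr[\tc(A)<K]\le e^{-K/4}\ \text{ if }c(A)\ge B,\qquad
\Pr[\tc(A)\ge K]\le e^{-K/6}\ \text{ if }c(A)\le B/4.
\]
If (a) fails, then by Fact~\ref{fact:ff} the first event occurs for $A=\partial^+S$ and some cut $S$. If (b) fails for $\tau$, let $S$ be a minimum cut of $G_\tau$. Then the second event occurs for $A=\{(u,v)\in\partial^+S:\tau(u)<\tau(v)\}$. There are at most $2^n$ sets of the first form and $n!\,2^n$ of the second. So the failure probability is at most $2(2n)^ne^{-K/6}\le2(2n)^{-n}\le1/8$.
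\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:approx}]
The output is always a flow in $G$. The time limit in the third step is $O((n^2+nK)\log^4n)=O(n^2\log^5n)$, and it dominates the other steps.

Suppose $B\le\opt(G)$, and fix any rounding that satisfies (a) and (b). By (a) and Markov's inequality, the third step finishes with probability at least $3/4$. Its order has $\opt(\tG_\tau)\ge K$, so (b) and integrality give $\opt(G_\tau)\ge\lceil B/4\rceil$. Lemma~\ref{lem:dag} then returns a flow of value at least $B/8$. This happens with probability at least $\frac78\cdot\frac34>\frac12$.
\end{proof}

\paragraph{From Approximate to Exact.}
It remains to guess $B$ and repeat.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with $f=0$ and perform the following round as long as $G_f$ has an $(s,t)$-path. First compute the largest $\beta$ such that $G_f$ has an $(s,t)$-path with all capacities at least $\beta$. This takes $O(n^2)$ time by the bottleneck version of Dijkstra's algorithm. Then run Algorithm~\ref{alg:approx} on $G_f$ with $B=2^i\beta$ for each integer $0\le i\le2\log_2n$, and add to $f$ the returned flow of largest value. A round takes $O(n^2\log^6n)$ time. By Fact~\ref{fact:ff}, $f$ is maximum when the algorithm stops.

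The vertices reachable from $s$ by edges of residual capacity above $\beta$ form a cut, so $\beta\le\opt(G_f)\le n^2\beta$. Hence one guess satisfies $B\le\opt(G_f)<2B$. By Lemma~\ref{lem:approx}, with probability at least $1/2$ the round reduces $\opt(G_f)$ by at least a $1/16$ fraction. No round increases it.

After $r$ rounds we therefore have $\E[\opt(G_f)]\le(31/32)^r\,nU$. For $r=\lceil32\ln(n^{\gamma+1}U)\rceil$ this is at most $n^{-\gamma}$. Since $\opt(G_f)$ is a nonnegative integer, it is then $0$ with probability at least $1-n^{-\gamma}$.
\end{proof}

\section{Cut Sampling: Proof of Lemma~\ref{lem:sampler}}\label{sec:sampler}

Let $T=\lceil2\log_2n\rceil$, so that there are never more than $2^T$ edges. We partition the edges into nonempty \emph{bags}. All edges in a bag $X$ have the same level $j(X)$, and each bag also has a \emph{tier} in $\{0,\dots,T\}$. We maintain the invariant that \emph{bags of the same level and tier share no vertex}. Each vertex thus meets $O(\log^2n)$ bags.

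\subsection{The Operations}

\paragraph{Insertions and Deletions.}
Consider the $k$-th insertion at level $j$, and let $i\le T$ be the largest integer such that $2^i$ divides $k$. We \emph{merge} the new edge and all bags of level $j$ and tier at most $i$ into one new bag of tier $i$. A deletion just removes the edge from its bag. Empty bags are discarded. Both operations preserve the invariant.

\paragraph{Splitting a Bag.}
Each edge has two \emph{ends}, one at each endpoint. The \emph{light side} of a bag $X$ is whichever of $S$ and $V\setminus S$ contains fewer of its $2|X|$ ends, with ties going to $S$. Let $x(X)\le|X|$ be the number of ends on the light side. Let $a(X)$ count the edges of $X$ that cross $S$, and let $b(X)$ count those with both ends on the light side. Then
\begin{equation}\label{eq:ends}
x(X)=a(X)+2b(X).
\end{equation}
To \emph{split} $X$, we \emph{move} the $b(X)$ edges inside the light side to a new bag of the same level and tier, and delete the $a(X)$ crossing edges. The new bag and the remainder of $X$ lie on opposite sides of $S$, so the invariant is preserved. We then \emph{reinsert} the crossing edges one at a time, at their old level, as ordinary insertions.

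\paragraph{Sampling.}
A call to \textsc{Sample} repeats the following \emph{trial} until it returns.
\begin{enumerate}
\item Pick a bag $X$ with probability proportional to $2^{-j(X)}x(X)$.
\item Pick a uniformly random end of $X$ on its light side, and let $e$ be the edge of that end.
\item Independently, with probability $1/x(X)$, split $X$.
\item If $e$ crosses $S$, return $e$.
\end{enumerate}

\paragraph{Implementation.}
For each bag we keep two weighted lists of its vertices, one for each side of $S$, weighted by degree in the bag. For each of these vertices we keep its edges in the bag, in a list with unit weights. A global weighted list holds the bags, with weights $2^{J-j(X)}x(X)$. We also record the bag of each edge, the bags that meet each vertex, and the bags of each level and tier.

Adding an edge to a bag or removing it then takes $O(\log n)$ time, and so do steps 1 and 2 of a trial. A merge takes $O(\log n)$ time per edge of the resulting bag. A split scans only the light side, so it takes $O(x(X)\log n)$ time apart from the reinsertions. Moving a vertex into or out of $S$ takes $O(\log n)$ time for each bag it meets, hence $O(\log^3n)$ in total.

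\subsection{Analysis}

\paragraph{Correctness.}
Let $Z=\sum_X2^{-j(X)}x(X)$ at the start of a trial. A crossing edge $e$ has exactly one end on the light side of its bag, so the trial returns $e$ with probability
\[
\frac{2^{-j(e)}}{Z}=\frac{2^{-j(e)}}{W}\cdot\frac WZ.
\]
The first factor is the same in all trials of a call, because a split does not change $S$, the edge set, or the levels. The second factor is the probability that the trial succeeds, and it is at least $2^{-J}/n^2$. So the call ends almost surely, and it returns $e$ with probability exactly $2^{-j(e)}/W$, whatever the state at its start.

\paragraph{Running Time.}
Over the whole execution, let $R$ be the number of trials and $A$ the number of reinsertions. Let $M$ be the total size of the bags created by merges, and $P$ the total number of edge moves in splits. There are at most $Q+A$ insertions, counting reinsertions. By \eqref{eq:ends}, the values $x(X)$ sum to $A+2P$ over all splits. So the total time is
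\begin{equation}\label{eq:time}
O\bigl(n+Q\log^3n+(R+A+M+P)\log n\bigr).
\end{equation}

\begin{claim}\label{claim:moves}
$M\le(T+1)(Q+A)$ and $P\le TM$.
\end{claim}
\begin{proof}
We first show that a merge into tier $i$ creates a bag of at most $2^i$ edges. This is clear for $i=T$. For $i<T$, suppose the merge is caused by the $k$-th insertion at its level. Then $k-2^i$ is either $0$ or a multiple of $2^{i+1}$. So tiers $0,\dots,i$ of this level were empty after $k-2^i$ insertions, and they now hold only edges inserted since then. At most a $2^{-i}$ fraction of the insertions at each level merge into tier $i$. Hence each tier contributes at most $Q+A$ to $M$.

A bag never grows after it is created, and a split moves edges to a bag of size $b(X)\le|X|/2$. So after each merge that it takes part in, an edge is moved at most $T$ times before it is next merged or deleted. This gives $P\le TM$.
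\end{proof}

\begin{claim}\label{claim:trials}
$\E[A]\le\E[Q]$ and $\E[R]=\E[A]+2\E[P]$.
\end{claim}
\begin{proof}
Consider a trial, conditioned on the past and on the chosen bag $X$. Write $a,b,x$ for $a(X),b(X),x(X)$. The trial succeeds with probability $a/x$. It splits $X$ with probability $1/x$, so in expectation it reinserts $a/x$ edges and moves $b/x$ edges.

Summing these nonnegative quantities over all trials shows that $\E[A]$ equals the expected number of successful trials. This is at most $\E[Q]$, since each success ends a call. The second statement follows in the same way from $1=a/x+2b/x$, which is \eqref{eq:ends}.
\end{proof}

The two claims give $\E[R+A+M+P]=O(T^2\,\E[Q])$. By \eqref{eq:time}, the expected total time is $O(n+\E[Q]\log^3n)$. This proves Lemma~\ref{lem:sampler} and completes the proof of Theorem~\ref{thm:main}.

\end{document}
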